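# Contractible n-polyhedra are (n−1)-collapsible for n ≥ 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q(n)$ be the least $q$ such that $X\times I^q$ is collapsible for every compact contractible polyhedron $X$ of dimension at most $n$. Zeeman's conjecture says that $q(2)=1$. For $n\ge3$, theorems of Cohen (1975) and Berstein–Cohen–Connelly (1978) give $n-1\le q(n)\le 2n$. We prove that $q(n)=n-1$ for every $n\ge5$, and that $q(n)\le4$ for $n\le4$.

## 1. Introduction

We work in the PL category. A compact polyhedron $X$ is *$q$-collapsible* if $X\times I^q$ collapses to a point.

### Previous results

Clearly $q(1)=0$, and Zeeman [Z] conjectured that $q(2)=1$. Dierker [Di] showed that each contractible polyhedron is $q$-collapsible for some $q$. The best previous bounds known to me are the following.

* **Upper bound.** Cohen [C1] proved that $q(n)\le2n$ for $n\ge3$ and that $q(2)\le6$. The latter becomes $5$ if one assumes the four-dimensional Poincaré conjecture (see [BL]).
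* **Lower bound.** Cohen [C2] proved that $q(n)\ge2$ for $n\ge3$. Berstein, Cohen and Connelly [BCC] (see also [MZ, Remark 1.13]) proved that if $P$ is an $(n-1)$-dimensional spine of a non-simply-connected homology $n$-sphere, then the suspension $\Sigma P$ is not $(n-2)$-collapsible. Thus $q(n)\ge n-1$ for $n\ge3$.

Recently Dynnikov [Dy] reduced the case $n=2$ to standard polyhedra. He deduced that Zeeman's conjecture is equivalent to the stable Andrews–Curtis conjecture. His paper concerns two-dimensional polyhedra and does not change these bounds.

### New results

**Theorem A.** *Every compact contractible $n$-polyhedron is $\max(n-1,4)$-collapsible. Consequently*
$$q(n)=n-1\qquad\text{for all } n\ge5 .$$

For $n=2$ the same formula is Zeeman's conjecture. We do not determine $q(2)$, $q(3)$ or $q(4)$, but Theorem A lowers their upper bounds from $6,6,8$ to $4$.

The upper bound in Theorem A follows by applying Theorem B repeatedly, with $q$ fixed, and then applying Theorem C. The equality then follows from [BCC].

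**Theorem B.** *Let $X$ be a compact simply connected polyhedron of dimension $n\ge4$ with $H^n(X;\mathbb Z)=0$, and let $q\ge\max(n-1,4)$. Then $X\times I^q$ collapses to a copy of $X'\times I^q$, where $X'\subset X$ is a subpolyhedron of dimension at most $n-1$.*

**Theorem C.** *Every compact contractible polyhedron of dimension at most $3$ is $4$-collapsible.*

The guiding idea is Dynnikov's: a collapse need not use up the interval factor. He shows that $K\times I$ collapses to a folded copy of $K'\times I$, where $K'$ is a *special extraction* of the 2-polyhedron $K$. The same factor can therefore be used repeatedly. Theorem B applies this principle to lower the dimension.

To prove it, we perform surgery on a graph dual to the top cells of $X$. This requires discs that can be thickened by a full $q$-cube inside the singular space $X\times\mathbb R^q$. We obtain them in §§3–4 using special extractions.

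Standard facts about regular neighbourhoods, general position and handles are used as in [RS2]. We often use the rule
$$P\searrow P',\quad R_0\subset R\quad\Longrightarrow\quad P\times R\searrow (P'\times R)\cup(P\times R_0).\tag{1}$$

## 2. Spines

Fix a compact polyhedron $X$. Call $Y\subset X\times\mathbb R^q$ a *spine* if $X\times Q\searrow Y$ for some cube $Q\subset\mathbb R^q$. The same then holds for every larger cube. The next lemma lets us recover thickness after a collapse.

**Lemma 2.1.** *Let $Y\subset Z$ be compact polyhedra in $X\times\mathbb R^q$. If $Y$ is a spine, then so is some regular neighbourhood of $Y$ in $Z$.*

*Proof.* Choose $Q$ with $Z\subset X\times\operatorname{int}Q$ and $X\times Q\searrow Y$. Triangulate a neighbourhood of $X\times Q$ so that $Z$ is a subcomplex and the collapse is simplicial. Let $L$ be the barycentric subdivision. For a full subcomplex $A\subset L$, let $N(A)$ be its derived neighbourhood, the union of the stars of its vertices in the barycentric subdivision of $L$.

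Suppose that a vertex $a\in A$ has collapsible link in $A$. The star of $a$ is a cone. It meets $N(A-a)$ in a subset of its base, which is a copy of a regular neighbourhood of $\operatorname{lk}(a,A)$ in $\operatorname{lk}(a,L)$. This subset is collapsible, so the cone collapses to it. Thus $N(A)\searrow N(A-a)$.

An elementary collapse of a simplex $\sigma$ through a facet $\tau$ amounts to two such deletions. First delete the barycentre of $\tau$, whose link is a cone. Then delete the barycentre of $\sigma$, whose link is now a ball. Hence $N(X\times Q)\searrow N(Y)$.

Next, $N(Y)\searrow N(Y)\cap Z$. To see this, take the simplices $\sigma\not\subset Z$ of $L$ that meet $Y$, in order of decreasing dimension. Collapse each cell $\sigma\cap N(Y)$ through its face in the frontier of $N(Y)$.

Finally, by uniqueness of regular neighbourhoods, $N(X\times Q)$ is homeomorphic rel $X\times Q$ to the product of $X$ with a larger cube. ∎

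Let $f:X\to\mathbb R^q$ have graph $X_f$, and let $P\subset X\times\mathbb R^q$ be a compact polyhedron. Join each $(x,y)\in P$ to $(x,f(x))$ by the broken line that changes one coordinate at a time, in the order $y_q,y_{q-1},\dots,y_1$. The union of these lines is a polyhedron, the *shadow* $\operatorname{sh}P$.

**Lemma 2.2.** *The union $X_f\cup\operatorname{sh}P$ is a spine. Moreover, $\operatorname{sh}P$ collapses to $X_f\cap\operatorname{sh}P$, which has dimension at most $\dim P$.*

*Proof.* Collapse $X\times Q$ cylinderwise in the last coordinate, onto the hypersurface $y_q=f_q(x)$ together with the segments joining $P$ to it. Repeat inside that hypersurface with the projection of $P$, and so on. This proves the first claim.

For the second, collapse these families of segments cylinderwise, in the same order. What remains is the graph of $f$ over the projection of $P$ to $X$. ∎

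## 3. Tame null-homotopies in 2-polyhedra

### 3.1. Definitions

Let $S_m$ be the open cone on $m\ge0$ points. A *stratified complex* is a compact polyhedron $K$ with a finite set $K^0$ of *vertices* and a graph $K^1\supset K^0$, such that:

* $K\setminus K^1$ is a surface without boundary. Its components are the *sheets*.
* Near each point of $K^1\setminus K^0$, the pair $(K,K^1)$ is $(S_m\times\mathbb R,\ \text{apex}\times\mathbb R)$. The $m$ half-planes are the *pages*, and $m$ is the *degree*.

The components of $K^1\setminus K^0$ are *edges* (open intervals) and circles. The link of a vertex is a graph, whose vertices and edges we call *nodes* and *arcs*. Its nodes are the ends of edges of $K$. A *branch node* is one of degree at least $3$.

A *quasi-disc* $C$ is stratified in the same way, except that $C\setminus C^1$ has one boundary circle $\partial C$. We require that $C$ be contractible and contain a forest $F$, made of vertices and edges, such that $C\setminus F$ is a connected surface with boundary $\partial C$. For every open interval $a\subset\partial C$,
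$$C\searrow\partial C\setminus a.\tag{2}$$
Indeed, collapse all triangles of a triangulation along a dual spanning tree, starting in $a$. What remains is a tree containing $\partial C\setminus a$.

A map $h:C\to K$ from a quasi-disc or stratified complex is *tame* if:

1. $h^{-1}(K^j)=C^j$ for $j=0,1$;
2. $h$ is injective near each vertex;
3. at each point of $C^1\setminus C^0$, distinct pages go to distinct pages.

Compositions of tame maps are tame. We need two further observations.

**Normal form.** A tame map can be adjusted so that along $C^1\setminus C^0$ it is locally the product of an inclusion $S_l\subset S_m$ and a nondegenerate map $\mathbb R\to\mathbb R$. Redefine it in this way near $C^1$, using the same pages, and interpolate in the sheets.

**Refinement.** Suppose that the stratification of $K$ is refined, with $h(\partial C)$ still in a sheet. Put $h$ in normal form, with the new vertices on $K^1$ as regular values. Then make $h$ transverse, on the sheets, to the other new strata. With the pulled-back stratification on $C$, it is again tame.

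**Theorem 3.1.** *If a loop in a sheet of a stratified complex $K$ is null-homotopic in $K$, then it extends to a tame map of a quasi-disc.*

Call $K$ *bad* if the theorem fails for it.

### 3.2. Three moves

**Splitting.** Replace a vertex by one vertex for each component of its link.

**Contraction.** If $e$ is an edge with distinct endpoints, replace a regular neighbourhood of $\bar e$ by the cone on its frontier.

**Extraction** (Dynnikov [Dy, §4.2]). Let $v$ have connected link $G$. Suppose that a set $J$ of midpoints of arcs cuts $G$ into connected graphs $G_1,G_2$ with $G_1\cap G_2=J$. Choose minimal trees $T_i\subset G_i$ containing the half-arcs of $G_i$ at $J$. Replace the cone neighbourhood of $v$ by
$$\operatorname{cone}(G_1\cup T_2)\ \cup_{T_2}\ \operatorname{cone}(T_1\cup T_2)\ \cup_{T_1}\ \operatorname{cone}(T_1\cup G_2),$$
attached along $G_1\cup G_2$. The three apexes are vertices. Each node of $T_i$ gives a new edge joining two of them. Its degree is the degree of that node in $T_i$, which is at most $|J|$.

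**Lemma 3.2.** *If $K$ is bad, then so is the result $K'$ of any of these moves.*

*Proof.* Suppose that $K'$ is not bad. Take a null-homotopic loop in a sheet of $K$, and move it within its sheet off the modified neighbourhood. It is also null-homotopic in $K'$. For a splitting, this holds because $K$ is obtained from $K'$ by identifying points. In the other cases, one contractible neighbourhood has been replaced by another. So the loop bounds a tame quasi-disc $h:C\to K'$.

For a splitting or an extraction, compose $h$ with the natural map $K'\to K$, which includes each new cone in the old one. This map is tame. In an extraction it folds along $T_1$ and $T_2$, but it keeps distinct pages distinct.

For a contraction, let $N$ be the regular neighbourhood of $\bar e$ and $G$ its frontier, so that $N\setminus\bar e\cong G\times(0,1]$. Let $c\in C$ map to the new vertex. A neighbourhood of $c$ is identified by $h$ with the cone on a subgraph $H\subset G$. Replace it by a copy of $\bar e\cup(H\times(0,1])\subset N$. Doing this for every such $c$ gives a tame map to $K$. Its domain is a quasi-disc, whose forest now includes the copies of $\bar e$. ∎

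### 3.3. A minimal bad complex

The following reduction adapts Dynnikov's induction on edge degrees [Dy, §5].

**Lemma 3.3.** *If a bad complex exists, then there is one in which each component of the set $S$ of non-surface points is of one of two types:*

1. *a circle along which $K$ is locally $S_m\times\mathbb R$;*
2. *a wedge of circles of degree $3$, whose vertex has link homeomorphic to a simple 3-connected cubic graph.*

*Proof.* List the degrees $\ge3$ of the edges in non-increasing order. Such lists are well ordered lexicographically. Choose a bad $K$ with the least list.

Subject to this, maximize the number of vertices whose links have branch nodes. This number is at most twice the length of the list. After splitting, we may assume that all links are connected.

Let $e$ be an edge of degree $m\ge3$. It is a loop, since otherwise we could contract it. Let $u,u'$ be its ends in the link $G$ of its vertex.

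*(a) No set of fewer than $m$ arcs separates $u$ from $u'$.* Otherwise extract along a smallest such set. The new edges have degree less than $m$, and $e$ is no longer a loop. Contracting $e$ then gives a smaller list.

By Menger's theorem, every arc at $u$ therefore lies on one of $m$ arc-disjoint paths from $u$ to $u'$. In particular, no arc at a branch node is a loop or a bridge. It also follows that $G\setminus u$ is connected and that $G$ has no leaves.

*(b) No set of at most two arcs separates two branch nodes.* Otherwise extract along a smallest such set. The list is unchanged, and the number of vertices with branch nodes increases.

*(c) If $G$ has a node of degree at least $4$, then $G$ is homeomorphic to a graph $\Theta_m$ with two nodes joined by $m$ arcs.* Let $u$ be a node of maximal degree $m\ge4$, belonging to the edge $e$. Let $J$ consist of the midpoints of the arcs at $u$, and let $G_1=T_1$ be the star of $u$. Suppose that $G\not\cong\Theta_m$. We claim that $T_2$ can be chosen with all degrees less than $m$.

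If a first choice has a node $w$ of degree $m$, then $\Theta=T_1\cup T_2$ consists of $m$ paths from $u$ to $w$. It contains all arcs at these two nodes. Since $G\ne\Theta$, one of the paths has a branch node of $G$ in its interior.

By (b), some path in $G\setminus\{u,w\}$ joins two different paths of $\Theta$ and meets $\Theta$ only at its ends. Add it to $T_2$, and delete the segment from one of its ends to $w$. The resulting tree has branch degrees $3$ and $m-1$, which proves the claim.

Extract using this tree. There is exactly one new edge of degree $m$, and the other new edges have smaller degrees. That edge and $e$ form a path through the three new vertices. Contracting both gives a smaller list. This contradiction proves (c).

Thus a link with branch nodes is homeomorphic either to $\Theta_m$ or to a 3-edge-connected cubic graph with at least four nodes. In the first case, the vertex lies on a circle of type 1. In the second, the graph is simple and 3-connected, which gives type 2.

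Discard the components of $K$ that have no sheets. Every remaining link without branch nodes is an interval or a circle, so near such a vertex $K$ is a surface with boundary. Its boundary circles are of type 1, with $m=1$. ∎

### 3.4. Proof of Theorem 3.1

We show that a complex as in Lemma 3.3 is not bad. By the observation on refinement, we may take $K^1=S$ and let $K^0$ consist of the centres of the wedges.

A *transverse path* has its ends in sheets, avoids $K^0$, and meets $K^1$ finitely often. Each time, it passes from a page $i$ to a different page $j$. Write $(ij)$ for such a crossing. Let $\Pi(K)$ be the groupoid of transverse paths modulo:

* homotopy rel endpoints through transverse paths;
* cancellation of $(ij)(ji)$;
* cancellation of a simple closed curve in the link of a vertex.

Each relation is realized by a tame homotopy. The second gives a fold along an edge, and the third gives an embedded cone. Hence a loop in a sheet that is trivial in $\Pi(K)$ bounds a tame disc.

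Let $\gamma$ be a null-homotopic loop in a sheet. Choose a regular neighbourhood of $S$ missing $\gamma$. Its frontier consists of two-sided circles in sheets. Make a null-homotopy transverse to these circles. Their preimage cuts the disc into planar surfaces.

Working from the innermost surfaces outwards, it suffices to prove the following.

**Claim.** *If the inner boundary loops $\alpha_1,\dots,\alpha_p$ of one of these surfaces are trivial in $\Pi(K)$, then so is its outer boundary loop $\alpha_0$.*

This is clear if the surface maps to a sheet. Otherwise it maps to the neighbourhood $N$ of one component of $S$.

**Type 1.** Let $a_i\in\pi_1N=\mathbb Z$ be the class of $\alpha_i$. With suitable orientations, $a_0=\sum_{i\ge1}a_i$. Let $c$ be the frontier circle containing $\alpha_0$, and let $\ell>0$ be its degree over the core of $N$. The classes of those loops on $c$ that are trivial in $\Pi(K)$ form a subgroup $A\subset\ell\mathbb Z$.

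For $i\ge1$ we have $\operatorname{lcm}(a_i,\ell)\in A$. This is immediate if $\alpha_i$ lies on $c$. If it lies on another frontier circle $c'$, slide a crossing from $c$ to $c'$ around the core. This shows that the loops of class $\operatorname{lcm}(a_i,\ell)$ on $c$ and on $c'$ are conjugate in $\Pi(K)$, and the latter is a power of $\alpha_i$.

Therefore $A$ contains
$$\gcd_{i\ge1}\ \operatorname{lcm}(a_i,\ell)=\operatorname{lcm}\Bigl(\gcd_{i\ge1}a_i,\ \ell\Bigr).$$
This number divides $a_0$, so $a_0\in A$.

**Type 2.** Let $G$ be the cubic link, and define $\Pi(N)$ in the same way inside $N$. Regard each arc of $G$ as a single base point. If $i,j,k$ are the arcs at a node $u$, call the loop $(ij)(jk)(ki)$ the *twist* at $(u,i)$. It is defined up to inversion. Twists have three properties.

* The crossing $(ij)$ conjugates the twist at $(u,i)$ to the twist at $(u,j)$.
* Sliding along an edge of the wedge carries twists at one end to twists at the other.
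* The twists at the two ends $u,w$ of an arc $i$ agree.

For the third property, use 3-connectivity to extend $i$ to a subdivided $\Theta_3$ with branch nodes $u,w$. Its three simple closed curves identify the three crossings at $u$ with the corresponding crossings at $w$.

The crossings and the paths parallel to edges generate $\Pi(N)$. So, at a fixed base point, all twists generate one cyclic normal subgroup $\langle\tau\rangle$.

The quotient by this subgroup is $\pi_1N$. Indeed, once $(ij)(jk)=(ik)$ is imposed, the first two relations present the fundamental groupoid of $N$ minus its vertex. The third relation then kills $\pi_1G$.

Next we show that $\tau^2=1$. Every simple graph of minimum degree $3$ contains a subdivided complete graph on four nodes [Dir]. Choose one in $G$. Form a 2-complex with:

* a vertex for each of its six subdivided arcs;
* an edge for each of the twelve crossings at its four branch nodes;
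* a face for each of its seven simple closed curves.

Each edge lies in one triangle and one quadrilateral, and each vertex link is a 4-cycle. The complex is thus a closed connected surface of Euler characteristic $1$, namely $\mathbb{RP}^2$. Its fundamental group maps to $\Pi(N)$, with a twist in the image. Hence $\tau^2=1$.

Finally, transport a local orientation along a transverse path, using the surface $i\cup j$ at a crossing $(ij)$. This respects all three relations. A twist reverses orientation, because each of its three crossings reverses the direction induced on the edge. Therefore a loop in $\Pi(N)$ is determined by its class in $\pi_1N$ and its effect on orientation.

The planar surface gives a relation $\alpha_0=\prod_i g_i\alpha_i^{\pm1}g_i^{-1}$ in $\pi_1N$, and the paths $g_i$ can be chosen transverse. Every $\alpha_i$, including $\alpha_0$, lies on a two-sided circle. So both sides preserve orientation, and the relation holds in $\Pi(N)$. This proves the Claim and Theorem 3.1. ∎

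## 4. Thickening tame quasi-discs

**Lemma 4.1.** *Let $\gamma_1,\dots,\gamma_p$ be disjoint two-sided simple closed curves in sheets of $K$, each null-homotopic in $K$ and each with a given cell decomposition. Let $r\ge2$ and $s\ge\max(r,3)$, and regard $\mathbb R^r$ as a coordinate subspace of $\mathbb R^s$.*

*For arbitrarily small cubes $A=[-\varepsilon,\varepsilon]^r$, there are quasi-discs $C_i$ with $\partial C_i=\gamma_i$ and disjoint embeddings*
$$C_i\times A\longrightarrow K\times\mathbb R^s$$
*that are the identity on $\gamma_i\times0$ and carry $\sigma\times A$ onto itself for each cell $\sigma$ of $\gamma_i$.*

*Proof.* Theorem 3.1 gives a tame map $h$ from $C=\bigsqcup C_i$ to $K$. Put it in normal form, and make it an embedding on a collar of $\partial C$.

Choose $g:C^1\to\mathbb R^r$, constant near each vertex, so that $(h,g)$ embeds $C^1$. This is possible by general position, since the product of an edge with $\mathbb R^r$ has dimension at least $3$. We thicken a neighbourhood of $C^1\cup\partial C$ as follows.

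* Near a vertex $c$, use $(x,t)\mapsto(h(x),g(c)+t)$.
* Near $\partial C$, use $(x,t)\mapsto(h(x),t)$.
* An edge or circle of $C$ maps to a curve in the $(r+1)$-manifold $(K^1\setminus K^0)\times\mathbb R^r$. Take a thin tube about it, fibred by $r$-discs. By the disc theorem, we can match the fibres already chosen at its ends, up to a reflection. Multiply this tube, locally, by the substar $S_l\subset S_m$ occupied by $C$.

This gives an embedded $r$-disc bundle over a neighbourhood of $C^1\cup\partial C$.

The rest of $C$ is a compact surface mapping to the sheets. Extend the zero section over it as a locally flat immersion in general position in the $(r+2)$-manifold $(K\setminus K^1)\times\mathbb R^r$. There are no double points if $r\ge3$, and finitely many if $r=2$.

A normal block bundle given near the boundary of a locally flat submanifold extends over that submanifold [RS1, §4]. We thus obtain an $r$-block bundle over all of $C$, immersed in $K\times\mathbb R^r$. If $r=2$, use one further coordinate, supported near one preimage of each double point, to separate the two branches. When the bundle is thin enough, it is then embedded.

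Each $C_i$ is contractible, so the block bundle is trivial [RS1, §1]. A trivialization gives the required embeddings. ∎

## 5. Proof of Theorem B

Triangulate $X$ and put $k=n-1\ge3$. Regard $\mathbb R^k$ as the subspace of the last $k$ coordinates of $\mathbb R^q$.

### Step 1. A graph dual to the top cells

Fix an $n$-simplex $e$. Since $H^n(X;\mathbb Z)=0$, the cochain $e^*$ equals $\delta c$ for some integral $k$-cochain $c$. Mark $|c(\sigma)|$ interior points in each $k$-simplex $\sigma$, with the sign of $c(\sigma)$.

On the boundary of each $n$-simplex other than $e$, the marked points cancel when counted with incidence signs. Join them in cancelling pairs by disjoint arcs through its interior. Do the same in $e$, where one point is left over. Join that point to an interior point of $e$, called the *tip*. Keep only the component of the resulting graph that contains the tip.

Do this for every $e$, making the graphs disjoint by general position. Let $\Gamma$ be their union and $\Lambda$ the set of tips. Each component of $\Gamma$ contains exactly one tip, and so does each $n$-simplex.

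The signs allow us to thicken $\Gamma$ to a product
$$\Gamma\times D\subset X,\qquad D=[-3,3]^k,$$
whose fibres over marked points lie in $k$-simplices. At a marked point, $\Gamma$ enters every adjacent $n$-simplex. Hence $(\Gamma\setminus\Lambda)\times\operatorname{int}D$ is open in $X$.

Its complement $X_0$ is simply connected, because $X$ is obtained from $X_0$ by attaching cells of dimensions $k$ and $k+1$.

Choose a maximal forest $T\subset\Gamma$. Let $a_1,\dots,a_p$ be the remaining open edges, and let $\gamma_i$ be the cycle in $T\cup a_i$.

### Step 2. Thick discs spanning the cycles

Put $B^+=[-1,1]^{k-1}\times[0,2]$, and choose distinct points $t_1,\dots,t_p$ on its bottom face. Choose disjoint arcs $\beta_i\subset D$. Each is to start on $\partial D$, lie otherwise in $\operatorname{int}D$, and meet $B^+$ only at $t_i$, an interior point of the arc.

Let $K$ be the union of the annuli $\gamma_i\times\beta_i$ and the 2-skeleton of $X_0$, in a triangulation containing the circles along which the annuli meet $X_0$. Then $K$ is simply connected, and each $\gamma_i\times t_i$ is a two-sided curve in a sheet.

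Shorten $\Gamma$ slightly at its tips, keeping $K$ fixed, so that
$$K\cap(\Gamma\times B^+)=\bigcup_i\gamma_i\times t_i .$$
Choose $f:X\to\mathbb R^q$ with $f(x,t)=t$ on $\Gamma\times B^+$ and with last coordinate $f_q=0$ on $K$.

Apply Lemma 4.1 to the curves $\gamma_i\times t_i$, with $r=k-1$ and $s=q-1$. Multiply the result by $[1,1+\varepsilon]$ in the last coordinate. Writing
$$B=[-\varepsilon,\varepsilon]^{k-1}\times[1,1+\varepsilon],\qquad b=(0,\dots,0,1)\in\partial B,$$
we obtain disjoint copies of $C_i\times B$ in $K\times\mathbb R^q$. They miss $X_f$.

We now connect them to $X_f$. Triangulate $B$, and give $[0,1]\times B$ the usual ordered product triangulation. Define $\psi_i:[0,1]\times B\to B^+$ by linear extension of
$$\psi_i(0,t)=t,\qquad\psi_i(1,t)=t_i.$$
On each top simplex, the derivative of $\psi_i$ in the first variable belongs to $t_i-B$. So its last coordinate is negative. For small $\varepsilon$, the convex cones spanned by the sets $t_i-B$ meet pairwise only at $0$. Consider the embedded collars
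$$\gamma_i\times[0,1]\times B\to X\times\mathbb R^q,\qquad(x,u,t)\mapsto\bigl((x,\psi_i(u,t)),\,t\bigr).$$
By these properties of $\psi_i$, they meet $X_f$ and each other only at $u=0$. They meet $K\times\mathbb R^q$ only at $u=1$, exactly in the sets $\partial C_i\times B$.

Let $V_i$ be the union of the $i$th collar and the $i$th thick disc. Absorbing the collar into $C_i$, write $V_i=C_i\times B$. From now on identify $X_f$ with $X$. Then
$$V_i\cap X=\partial C_i\times B=\gamma_i\times B.$$
The two product structures on this set agree on $\gamma_i\times b$ and have the same block over each edge of $\gamma_i$. The $V_i$ are disjoint outside $X$.

### Step 3. A spine containing the thick discs

Put
$$P=\bigcup_i C_i\times b,\qquad Y=X\cup\operatorname{sh}P,\qquad Z=Y\cup\bigcup_iV_i .$$
By Lemma 2.2, $Y$ is a spine.

Each $V_i$ lies in $\{y_q\ge1\}$. Each point $(x,y)$ of $P\setminus X$ has $y_q=1$ and $f_q(x)<1$. Thus $\operatorname{sh}P\setminus P$ lies in $\{y_q<1\}$, and
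$$Y\cap V_i=(\partial C_i\times B)\cup(C_i\times b).$$

A regular neighbourhood of $Y$ in $Z$ therefore meets $V_i$ in
$$(\text{a collar of }\partial C_i)\times B\ \cup\ C_i\times B',$$
where $B'$ is $B$ scaled down about $b$. This neighbourhood is homeomorphic to $Z$ rel $Y$. Away from a double collar $\partial C_i\times[0,2]$, use the scaling $B\to B'$. On the double collar, use a homeomorphism of balls
$$[0,2]\times B\to([0,1]\times B)\cup([0,2]\times B')$$
that fixes $(0\times B)\cup([0,2]\times b)$ and is the scaling on $2\times B$.

By Lemma 2.1 and uniqueness of regular neighbourhoods, some spine is homeomorphic to $Z$ rel $Y$. Hence *any subpolyhedron of $Y$ to which $Z$ collapses is a spine*.

### Step 4. The collapse

We collapse $Z$ in four stages.

**(i) Empty the tubes.** By (1) and (2),
$$V_i\searrow(C_i\times\partial B)\cup\bigl((\gamma_i\setminus a_i)\times B\bigr).$$
This collapse is valid in $Z$. The set $a_i\times\operatorname{int}B$ is open in $X$ and meets no other $V_j$, while the shadow meets $V_i$ only in $C_i\times\partial B$. Next, $T\searrow\Lambda$ gives
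$$T\times B\searrow(T\times\partial B)\cup(\Lambda\times B).$$

**(ii) Remove the top cells of $X$.** What remains of each $n$-simplex is a connected $n$-manifold, and the copy of $B$ over its tip is now a free face. Triangulate, and collapse all $n$-simplices of this manifold along a dual spanning tree starting at that face.

Only simplices of dimensions $n$ and $n-1\ge3$ are removed. The shadow meets $X$ in dimension at most $2$, so it does not interfere. The set $\Gamma\times\partial B$ is retained. The remaining part of $X$ has dimension at most $n-1$.

**(iii) Remove the walls of the thick discs.** The $(n-1)$-dimensional set $a_i\times\partial B$ now contains a free face of $C_i\times\partial B$. Choose a small product cell $a\times\Delta$ inside it. Here $a\subset\partial C_i$ is an open interval and $\Delta\subset\partial B\setminus b$ is a $(k-1)$-ball.

By (1) and (2), collapse $C_i\times\Delta$ to $(C_i\times\partial\Delta)\cup((\partial C_i\setminus a)\times\Delta)$. The ball $\Delta'=\partial B\setminus\operatorname{int}\Delta$ collapses to $b$. So (1) then collapses $C_i\times\Delta'$ to $(C_i\times b)\cup(\partial C_i\times\Delta')$. Everything that remains lies in $X\cup\operatorname{sh}P$.

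**(iv) Remove the shadow.** Collapse it into $X$ by Lemma 2.2.

We have reached the graph of $f$ over a subpolyhedron $X'$ of dimension at most $n-1$. By Step 3, this graph is a spine. Apply Lemma 2.1 to its inclusion in
$$\{(x,f(x)+y):x\in X',\ y\in[-1,1]^q\}.$$
The resulting spine is homeomorphic to $X'\times I^q$. ∎

## 6. Proof of Theorem C

Let $X$ be contractible of dimension $2$ or $3$, since lower dimensions are trivial. We first find a spine in $X\times\mathbb R^4$ consisting of a 5-manifold with 3-cells attached. We then use handle trading and the Whitney trick.

### Step 1. A cell structure

We claim that $X$ has a regular cell structure whose 1-skeleton is bipartite and has a perfect matching.

Triangulate $X$ and take the standard cubical subdivision. Its vertices are the barycentres of simplices, and its edges record incidences of codimension one. This graph is bipartite by parity of dimension.

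Let $v_0$ be a vertex of a triangle. The simplicial chain complex $C_*(X,v_0;\mathbb Q)$ is acyclic, so
$$\partial+\partial^*:C_{\rm even}\to C_{\rm odd}$$
is invertible. A nonzero term of its determinant matches all barycentres except $v_0$.

Cut a square at $v_0$ along the diagonal from $v_0$, subdivide the diagonal at its midpoint, and match that midpoint with $v_0$. The graph remains bipartite, which proves the claim.

### Step 2. The 0- and 1-handles

Fix a cube $Q\subset\mathbb R^4$. For a matched edge $e$, put $Q_e=Q$. For the unmatched edges, choose disjoint cubes $Q_e\subset\operatorname{int}Q$. Then
$$H=\bigcup_e e\times Q_e$$
is a 5-dimensional handlebody. The matched edges give its 0-handles and the others give its 1-handles.

It is orientable. To orient it, direct matched edges from even to odd vertices, direct unmatched edges the other way, and use product orientations.

For a vertex $v$, let $\Phi_v$ be $v\times Q$ with the interiors of the feet of the 1-handles removed. It is a simply connected 4-manifold in $\partial H$, with boundary $\bigcup_{e\ni v}v\times\partial Q_e$.

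### Step 3. Curves and discs in $\partial H$

Choose distinct points $z_{t,e}\in\partial Q_e$, one for each 2-cell $t$ containing $e$. For a fixed $t$, join the segments $e\times z_{t,e}$ cyclically by proper arcs in the manifolds $\Phi_v$. This gives a circle $c_t\subset\partial H$ of degree one over $\partial t$.

Make these circles disjoint. A small neighbourhood of $c_t$ in $\partial H$ lies in $\partial t\times\mathbb R^4$.

Let $\sigma$ be a 3-cell. Each edge $e$ of $\sigma$ lies in two of its 2-cells, say $t$ and $t'$. Join $z_{t,e}$ to $z_{t',e}$ by an arc $\beta_{\sigma,e}\subset\partial Q_e$, in general position.

At a vertex $v$ of $\sigma$, the arcs $v\times\beta_{\sigma,e}$ and the arcs $c_t\cap\Phi_v$ with $t\subset\sigma$ form a circle in $\Phi_v$. Span it by an embedded disc $\delta_{\sigma,v}\subset\Phi_v$. This is possible because homotopic circles in a 4-manifold are isotopic. By general position, the interiors of these discs miss all the curves and meet each other in finitely many points.

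### Step 4. The 2-handles

Take thin regular neighbourhoods $c_t\times D^3$ in the orientable manifold $\partial H$. Each is a locally flat two-sided hypersurface in $\partial t\times\mathbb R^4$.

This hypersurface is ambient isotopic, as a set, to the standard $\partial t\times D^3$. Indeed, the core circles are isotopic. Their normal framings differ by an element of $\pi_1SO(4)$, which can be represented by rotations preserving $D^3$.

Extend the isotopy over $t\times\mathbb R^4$ using a collar of $\partial t$. For a large cube $Q^+$, we obtain
$$t\times Q^+\searrow(\partial t\times Q^+)\cup(h_t\times[0,1]),\tag{3}$$
where $h_t=h_t\times0\cong D^2\times D^3$ is attached along $c_t\times D^3$. Thus
$$W=H\cup\bigcup_th_t$$
is a 5-manifold. It is homotopy equivalent to the 2-skeleton of $X$, so it is simply connected.

### Step 5. The 3-cells

For a 3-cell $\sigma$, take the cores of the $h_t$ with $t\subset\sigma$, the strips $e\times\beta_{\sigma,e}$, and the discs $\delta_{\sigma,v}$. Together they form an embedded sphere
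$$\Sigma_\sigma\subset W\cap(\partial\sigma\times\mathbb R^4)$$
of degree one over $\partial\sigma$.

Each $\delta_{\sigma,v}\cap\partial W$ is a slightly smaller disc. The complement of these smaller discs in $\Sigma_\sigma$ is connected, and it lies in the handles belonging to the edges and 2-cells of $\sigma$. Push this complement into the interior of the union of those handles, in general position. Since $2+2<5$, we obtain the following property.

> (∗) The spheres are embedded. Their intersections with $\operatorname{int}W$ are connected and pairwise disjoint. Their union meets $\partial W$ in a polyhedron that collapses to a graph.

The last assertion holds because that polyhedron is a union of discs meeting in finitely many points.

In the 6-manifold $\partial\sigma\times\mathbb R^4$, the sphere $\Sigma_\sigma$ is ambient isotopic to $\partial\sigma\times0$, by general position. Hence, for large $Q^+$, the ball $\sigma\times Q^+$ collapses to $\partial\sigma\times Q^+$ together with a 3-cell attached along $\Sigma_\sigma$.

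In one of the $h_t$, choose a small 5-ball $U$ that meets $\partial W$ in a 4-ball and misses $H$ and the spheres. Now collapse $X\times Q^+$ over the cells of $X$, in order of decreasing dimension.

* Over the 3-cells, use the collapses just described.
* Over the 2-cells, use (3). Then collapse each $h_t\times[0,1]$ down to $h_t$ and its attaching region, but retain $U\times[0,1]$.
* Over the edges and vertices, collapse to $H$ using (1).

We are left with $W\cup(U\times[0,1])$, with 3-cells attached along spheres satisfying (∗).

### Step 6. Removing the 1-handles

After merging the 0-handles, suppose that $W$ has $m$ 1-handles. Introduce $m$ cancelling pairs of 2- and 3-handles inside $U$. This writes
$$W=W'\cup(m\text{ 3-handles}),\qquad W'\cong W\mathbin{\natural}m(S^2\times D^3).$$
Extend the cores of the 3-handles by collars to disjoint 3-discs $\Delta_j\subset\operatorname{int}U$, with $\partial\Delta_j\subset\operatorname{int}W'$.

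Collapse $U\times[0,1]$ to $U\cup\bigcup_j\Delta_j\times[0,1]$. Collapse each 3-handle to its core and attaching region. Then collapse each $\Delta_j\times[0,1]$ through that core, which is now a free face.

The result is $W'$ with the old 3-cells, together with new 3-cells attached along the spheres $\partial\Delta_j$. Property (∗) holds for all these spheres in $W'$.

The manifold $W'$ can be built from one 0-handle and 2-handles alone. To see this, note that $\partial W$ is simply connected, because $W$ is built on it with handles of index at least $3$. Choose disjoint circles in $\partial W$, the $j$th running once over the $j$th 1-handle and missing the other 1-handles and the 2-handles.

In the simply connected 4-manifold $\partial W$, these circles form a trivial link. Attaching 2-handles along them with suitable framings therefore gives $W'$, and these handles cancel all the 1-handles.

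### Step 7. Cancelling the 2-handles

Our spine is contractible. Hence the attaching spheres $\Sigma_1,\dots,\Sigma_l$ of its 3-cells form a basis of $H_2(W')$. After handle slides, the cocores $D_1,\dots,D_l$ of the 2-handles satisfy $\Sigma_i\cdot D_j=\delta_{ij}$.

By (∗), the set $\partial W'\cap\bigcup_i\Sigma_i$ lies in a regular neighbourhood of a graph in $\partial W'$. By general position, the 2-spheres $\partial D_j$ miss that graph, so they can be isotoped off its neighbourhood. Make the cocores transverse to the spheres in the interior.

We use the following case of the Whitney lemma [Mi, Theorem 6.6; RS2, Chapter 5]. In a simply connected 5-manifold, let a connected oriented surface meet a connected oriented 3-dimensional submanifold transversely. If the complement of the latter is simply connected, then two intersection points of opposite sign can be removed by a compactly supported isotopy.

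Apply this to $\Sigma_i$ and $D_j$ in $\operatorname{int}W'$, with the other spheres and cocores deleted. The surface is connected by (∗). The complement of $D_j$ is an open 5-ball with a 2-dimensional set removed, so it is simply connected. Moving the cocores in this way, we arrange that each $D_j$ meets the union of the spheres in exactly one transverse point, which lies on $\Sigma_j$.

Take thin 2-handles about the cocores, so that the $j$th meets the spheres only in its core, a disc in $\Sigma_j$. Collapse each handle to its core and attaching region. The core is then a free face of the $j$th 3-cell, so collapse that cell through it.

Only the 0-handle remains. It is a 5-ball, and it collapses to a point. This proves Theorem C and completes the proof of Theorem A. ∎
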